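# Asymptotic velocity and asymptotic completeness for relativistic many-electron systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ particles with kinetic energies $\sqrt{p^2+m_j^2}$ which repel each other and move in a decaying external field of any sign. For every $N$ we prove that the asymptotic velocity exists and vanishes only on bound states. This covers atoms and molecules with static nuclei and Coulomb forces. For short-range forces we prove asymptotic completeness, with no weak-coupling condition and no assumption on eigenvalues or thresholds. The main ingredient is a propagation estimate, obtained by using the generator of dilations as a weakly conjugate operator and correcting it by the Legendre transform of the kinetic energy.

## 1. Introduction

Scattering experiments are interpreted on the premise that a system of interacting particles eventually splits into bound fragments which move freely. The mathematical form of this premise is *asymptotic completeness*. It is well understood when the kinetic energy is quadratic in the momentum. Heavy atoms, spin waves and massive quantum fields have other dispersion relations, and for them much less is known. The basic model is the kinetic energy $\sqrt{p^2+m^2}$, familiar from the theory of relativistic matter [He, LY].

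The aim of this paper is to prove completeness in this model for any number of electrons in the field of static nuclei, when the forces are of short range.

We first recall the non-relativistic theory. Completeness for short-range forces and general $N$ is due to Sigal and Soffer [SS]. Graf [Gr] based a second proof on estimates of the type
$$
\int_1^\infty\Big\|J_c\Big(\frac xt\Big)\Big(\frac{p_c}{m_c}-\frac{x_c}{t}\Big)e^{-itH}\psi\Big\|^2\,\frac{dt}{t}<\infty. \tag{1.1}
$$
Here $x_c,p_c,m_c$ are the centre of mass, the momentum and the mass of a cluster $c$, and $J_c$ localizes to the region where $c$ is isolated. Dereziński [De2] treated long-range forces, including the Coulomb force, through the *asymptotic velocity* $\lim e^{itH}(x/t)e^{-itH}$.

These arguments use Galilean invariance: the velocity $p_c/m_c$ is not changed by forces inside the cluster. For relativistic particles such forces conserve $p_c$, but not the velocity of the centre of mass, and the proof of (1.1) breaks down. Mourre estimates survive [De1, Ge]. Completeness for general $N$, however, is a long-standing open problem (see [DyG] and Section 2.2).

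Our starting point is the work of Fanelli, Mizutani, Roncal and Schiavone [FMRS] on the Heisenberg sublaplacian. They use the generator of dilations $A$ as a *weakly conjugate operator* in the sense of [BM]. Its commutator with the Hamiltonian is non-negative at all energies, though it has no positive lower bound, and $A$ can be modified without losing this sign.

The same structure is present here. Let $\omega_j$ be the kinetic energies, $v_j=\nabla\omega_j$ the velocities and $V_{ij}$ repulsive pair potentials. Without an external field,
$$
i[H,A]=\sum_j p_j\cdot v_j(p_j)-\sum_{i<j}(x\cdot\nabla V_{ij})(x_i-x_j)\ge0 .
$$
Let $\omega_j^*$ be the Legendre transform of $\omega_j$ and put $y=x/t$. Along classical trajectories,
$$
t\frac{d}{dt}\Big(\frac At-\sum_j\omega_j^*(y_j)\Big)=\sum_j\big(v_j(p_j)-y_j\big)\cdot\big(p_j-\nabla\omega_j^*(y_j)\big)-\sum_{i<j}(x\cdot\nabla V_{ij})(x_i-x_j). \tag{1.2}
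$$
The right-hand side is still non-negative, by convexity alone. We show that this positivity survives quantization and the addition of an external field with arbitrarily many bound states. It then takes the place of (1.1).

Our main results are Theorem 2.1, on the asymptotic velocity, and Theorem 2.2, on completeness. We do not treat attractive pair forces, nor completeness in the presence of Coulomb tails (see Remark 2.4).

## 2. Main results

Let $d,N\ge1$, $X=(\mathbb R^d)^N$, $m_j>0$ and $p_j=-i\nabla_{x_j}$. Set $\omega_j(\xi)=\sqrt{|\xi|^2+m_j^2}-m_j$ and
$$
H=H_0+\sum_jU_j(x_j)+\sum_{i<j}V_{ij}(x_i-x_j),\qquad H_0=\sum_j\omega_j(p_j).
$$
We fix $0<\varepsilon\le1$ and assume the following.

**(H1)** All potentials are real, tend to zero at infinity, and are $C^1$ for $|x|\ge R_0$ with gradient $O(|x|^{-1-\varepsilon})$. Each $U_j$ is bounded from $H^1(\mathbb R^d)$ to $L^2(\mathbb R^d)$.

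**(H2)** Each $V_{ij}$ is a non-increasing function of $|x|$, of class $C^1$ away from $0$. Near $0$, the functions $V_{ij}$ and $\widetilde V_{ij}:=-x\cdot\nabla V_{ij}\ge0$ are bounded or, if $d\ge3$, are $O(|x|^{-1})$.

**(H3)** The operator $H$ is self-adjoint on the Sobolev space $H^1$, and so is every operator obtained from it by deleting particles or potentials.

Condition (H3) is automatic for bounded potentials. Let $\mathbb B$ be the open unit ball of $\mathbb R^d$, and let $\mathcal H_{\rm pp}$ denote the closed span of the eigenvectors of an operator.

**Theorem 2.1** (Asymptotic velocity). *Assume (H1)–(H3). There is a projection-valued measure $E^+$ on $\mathbb B^N$, commuting with $H$, such that*
$$
\operatorname*{s-lim}_{t\to\infty}e^{itH}g(x/t)e^{-itH}=\int g\,dE^+ \tag{2.1}
$$
*for every bounded continuous $g$ on $X$. Moreover, $\operatorname{Ran}E^+(\{0\})=\mathcal H_{\rm pp}(H)$.*

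For $a\subset\{1,\dots,N\}$, write $x=(x^a,x_a)\in X^a\times X_a$, where $x^a=(x_j)_{j\in a}$. Let $h_a$ be the Hamiltonian on $L^2(X^a)$ of the particles in $a$, including their external potentials. For $a=\varnothing$ we take $h_a=0$ on $\mathbb C$. The channel Hamiltonians and channel spaces are
$$
H_a=h_a+\sum_{j\notin a}\omega_j(p_j),\qquad \mathcal H_a=\mathcal H_{\rm pp}(h_a)\otimes L^2(X_a).
$$

**Theorem 2.2** (Asymptotic completeness). *Assume (H1)–(H3) and*
$$
|U_j(x)|+V_{ij}(x)=O(|x|^{-1-\varepsilon}),\qquad |x|\to\infty. \tag{2.2}
$$
*Then the wave operators $\Omega_a^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_a}$ exist on $\mathcal H_a$, and*
$$
L^2(X)=\bigoplus_{a\subset\{1,\dots,N\}}\operatorname{Ran}\Omega_a^\pm ,
$$
*where the sum is orthogonal.*

**Remark 2.3.** Let $d=3$, $\alpha,\kappa\ge0$, $0\le\gamma_k<1/2$, and let $R_1,\dots,R_n$ be distinct points. The potentials
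$$
U_j(x)=-\sum_{k=1}^n\gamma_k\frac{e^{-\kappa|x-R_k|}}{|x-R_k|},\qquad V_{ij}(x)=\alpha\frac{e^{-\kappa|x|}}{|x|} \tag{2.3}
$$
satisfy (H1)–(H3) for every $N$ (Appendix A). With physical constants this allows nuclear charges up to $68$. Theorem 2.1 includes the Coulomb case $\kappa=0$, and Theorem 2.2 applies to every $\kappa>0$. For identical particles both theorems restrict to each symmetry sector, and so they hold for fermions.

**Remark 2.4.** Under (H2), all bound fragments sit at the nuclei. Moving bound clusters have dispersion relations of their own, for which (1.2) gives no sign. That part of the general problem remains open, as does completeness with modified wave operators for (2.3) with $\kappa=0$.

### 2.1. Spectral and scattering consequences

**Corollary 2.5.** *Under the assumptions of Theorem 2.2, $H$ has no singular continuous spectrum, and the scattering operator $\big((\Omega_b^+)^*\Omega_a^-\big)_{a,b}$ is unitary on $\bigoplus_a\mathcal H_a$.*

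*Proof.* The maps $\bigoplus_a\Omega_a^\pm$ are unitary and intertwine $\bigoplus_aH_a$ with $H$. On $\mathcal H_a$, the operator $H_a$ has pure point spectrum if $a=\{1,\dots,N\}$, and absolutely continuous spectrum otherwise. ∎

### 2.2. Known results

For quadratic kinetic energy, completeness for purely repulsive systems goes back to Lavine [La], who also used a positive commutator. For the general non-relativistic theory we refer to [SS, Gr, Ya, De2, DG], and to [AIIS] for its stationary side.

For other dispersion relations, Dereziński [De1] and Gérard [Ge] proved Mourre estimates. Zieliński [Zi] proved completeness for dispersive charge transfer models. Soffer and Wu [SW] proved it for a class of systems of three quasi-particles, which is not confined to repulsive forces. For recent work on a single particle with fractional kinetic energy, see [IM]. To the best of our knowledge, Theorems 2.1 and 2.2 are the first results of their kind for relativistic kinetic energy which hold for every $N$, at large coupling, and with several scattering channels.

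Several devices below are taken from the non-relativistic theory:

- the limits in Proposition 4.2 are those of Deift and Simon [DS];
- the first-order correction of the cutoff, and the flattening of the vector field on a scale $t^\beta$, follow [Gr, De2];
- Lemma 4.1 is the usual maximal velocity argument [SS, DG];
- Proposition 4.3 is a many-body form of the RAGE theorem.

The points specific to the present problem are the use of (1.2) and the cutoffs adapted to it.

### 2.3. Organization of the paper

Section 3 proves the propagation estimate, Theorem 3.1. Section 4 deduces the main theorems from it. Appendix A verifies (H3) for the potentials (2.3), and Appendix B records the operator calculus that we use.

### 2.4. Notation

- Inner products are antilinear in the first entry, and $\|\cdot\|_s$ is the norm of $H^s(X)$.
- We write $y=x/t$, $\psi_t=e^{-itH}\psi$ and $\langle M\rangle_t=\langle\psi_t,M\psi_t\rangle$.
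- In identities and inequalities between forms, $O(\mu)$ is a form bounded by $C\mu\|u\|_1\|u'\|_1$.
- $\chi$ is a fixed smooth non-decreasing function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.
- The symbol classes $S_L^k$ and the Weyl quantization $b^w$ are defined in Appendix B.

By (H3), $e^{-itH}$ is bounded on $H^{\pm1}$ uniformly in $t$. By (H1), (H2) and Hardy's inequality, $U_j$, $V_{ij}$ and $\widetilde V_{ij}$ are bounded from $H^1$ to $L^2$, and hence from $L^2$ to $H^{-1}$.

## 3. A propagation estimate

The velocity $v_j=\nabla\omega_j$ is a diffeomorphism from $\mathbb R^d$ onto $\mathbb B$. Its inverse is
$$
\eta_j(y)=\nabla\omega_j^*(y)=\frac{m_jy}{\sqrt{1-|y|^2}} .
$$
For $y_j\in\mathbb B$ put
$$
q_j=\xi_j-\eta_j(y_j),\qquad D_j=(v_j(\xi_j)-y_j)\cdot q_j\ge0 .
$$
Given $\rho\in C_c^\infty(\mathbb B;[0,1])$ and $t\ge1$, define
$$
D_\rho=\sum_j\rho(y_j)D_j\in S^1_t,\qquad Q_t[u]=\langle u,D_\rho^wu\rangle+\Lambda t^{-1}\|u\|_1^2 .
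$$
By (B.2), we can fix $\Lambda$ so large that $Q_t[u]\ge t^{-1}\|u\|_1^2$.

**Theorem 3.1.** *Assume (H1)–(H3). Suppose that $\rho$ vanishes near $0$, or that all $U_j$ vanish. Then, for $\psi\in H^1$,*
$$
\int_1^\infty\Big(Q_t[\psi_t]+\sum_{i<j}\big\langle\rho(y_i)\rho(y_j)\widetilde V_{ij}\big\rangle_t\Big)\frac{dt}t\lesssim\|\psi\|_1^2 .
$$

We first prove two lemmas.

**Lemma 3.2.** *For $y_i,y_j$ in a compact subset of $\mathbb B$ and $\lambda>0$,*
$$
D_j\simeq\min(|q_j|,|q_j|^2),\qquad |v_i-y_i||q_j|\lesssim D_i+D_j,\qquad |q_j|\le\lambda+C_\lambda D_j .
$$
*If $b\in S_t^1$ is real and $|b|\lesssim D_\rho$, then*
$$
|\langle u,b^wu'\rangle|\lesssim Q_t[u]^{1/2}Q_t[u']^{1/2}. \tag{3.1}
$$

*Proof.* We have $D_j=\int_0^1q_j\cdot\nabla^2\omega_j(\eta_j+\tau q_j)q_j\,d\tau$. Restricting the integral to $\tau|q_j|\le1$ gives the lower bound for $D_j$. The upper bound follows from $|v_j-y_j|\lesssim\min(1,|q_j|)$. The next two inequalities follow by separating the cases $|q_j|\le1$ and $|q_j|>1$. Finally, (B.2) applied to $CD_\rho\pm b$ gives $\pm b^w\lesssim Q_t$, which implies (3.1). ∎

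**Lemma 3.3.** *Let $b=\sum_jW_j(x)\cdot\xi_j+g(x)\in S_L^1$ be real. Suppose that $W_i=W_j$ where $x_i=x_j$, and that $W_j=0$ for $|x_j|\le2R_0$ whenever $U_j\ne0$. Then, as forms on $H^1$,*
$$
i[H,b^w]=(v\cdot\nabla_xb)^w-\sum_jW_j\cdot\nabla U_j-\sum_{i<j}(W_i-W_j)\cdot\nabla V_{ij}+O(L^{-2}). \tag{3.2}
$$
*If $W_j=w(x_j)$ for all $j$, where $w$ is the gradient of a convex function, then $-(W_i-W_j)\cdot\nabla V_{ij}\ge0$.*

*Proof.* The kinetic term is given by (B.1). For a potential $P$ and $u,u'\in C_c^\infty$,
$$
i\langle Pu,b^wu'\rangle-i\langle b^wu,Pu'\rangle=\int P\operatorname{div}(W\bar uu')\,dx .
$$
We integrate by parts. For $P=V_{ij}$, the boundary term at $|x_i-x_j|=r$ is $O(r^dV_{ij}(r))$, which tends to zero with $r$. The result is
$$
-(W_i-W_j)\cdot\nabla V_{ij}=\frac{(W_i-W_j)\cdot(x_i-x_j)}{|x_i-x_j|^2}\,\widetilde V_{ij}. \tag{3.3}
$$
This is bounded by $C\widetilde V_{ij}$, so (3.2) extends to $H^1$. The last assertion follows from (3.3). ∎

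Suppose now that $b$ depends smoothly on $t$. Let $H_1,H_2$ satisfy (H1)–(H3), and let $\phi_t=e^{-itH_1}\phi$ and $\psi_t=e^{-itH_2}\psi$ with $\phi,\psi\in H^1$. These curves are continuous in $H^1$ and $C^1$ in $L^2$, so
$$
\frac d{dt}\langle\phi_t,b^w\psi_t\rangle=\big\langle\phi_t,\big((\partial_tb)^w+i[H_1,b^w]\big)\psi_t\big\rangle+i\langle b^w\phi_t,(H_1-H_2)\psi_t\rangle. \tag{3.4}
$$
We write $\mathbf Db=t(\partial_t+v\cdot\nabla_x)b$. On functions of $(y,\xi)$, $\mathbf D$ acts as $(v-y)\cdot\nabla_y$.

*Proof of Theorem 3.1.* We divide the proof into three steps.

*Step 1: the conjugate operator.* Choose $c<c'<1$ with $\operatorname{supp}\rho\subset\{|y|\le c\}$. Let $\theta$ be smooth and non-increasing, equal to $1$ on $[0,c]$ and to $0$ on $[c',\infty)$. Put $f(r)=\int_0^r\theta$. Fix $\beta<1$ with $\beta(1+\varepsilon)>1$, so that $\beta>1/2$, and set $\delta_t=t^{\beta-1}$. Define
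$$
w_t(y)=\chi\Big(\frac{|y|}{\delta_t}\Big)f(|y|)\frac y{|y|},\qquad G_j(y)=\int_0^{|y|}\frac{m_jr\,\theta(r)}{\sqrt{1-r^2}}\,dr,
$$
$$
b=\sum_jb_j,\qquad b_j=w_t(y_j)\cdot\xi_j-G_j(y_j).
$$
If all $U_j$ vanish, we omit the factor $\chi$ and put $\delta_t=0$.

The field $w_t$ is bounded and is the gradient of a convex function. It equals $y$ for $2\delta_t\le|y|\le c$, and $\nabla G_j=\theta\eta_j$. The symbols $b$ and $\mathbf Db$ belong to $S^1_L$ with $L=t^\beta$. From now on $t$ is so large that $w_t(y)=y$ on $\operatorname{supp}\rho$ and Lemma 3.3 applies.

*Step 2: the kinetic term.* We drop the index $j$ on $y$, $\xi$ and $v$. Suppose first that $r=|y|\ge2\delta_t$. Let $\xi^\perp$ be the component of $\xi$ orthogonal to $y$. Then $\nabla w_t\,\xi=\theta\xi+(f/r-\theta)\xi^\perp$, and so
$$
\mathbf Db_j=\theta(r)D_j+\Big(\frac{f(r)}r-\theta(r)\Big)\frac{|\xi^\perp|^2}{\sqrt{|\xi|^2+m_j^2}}\ \ge\ \rho(y)D_j .
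$$
The inequality holds because $f$ is concave, which gives $f/r\ge\theta$.

Suppose next that $|y|\le2\delta_t$. There $\nabla w_t$ is bounded, while $y$, $\nabla G_j$ and $t\,\partial_tw_t$ (taken at fixed $y$) are $O(\delta_t)$. Hence
$$
\mathbf Db_j\ge v\cdot\nabla w_t\,\xi-C\delta_t\langle\xi\rangle\ge-C\delta_t\langle\xi\rangle ,
$$
because $\nabla w_t\ge0$ and $v$ is a positive multiple of $\xi$.

Thus $\mathbf Db\ge D_\rho-C\delta_t\langle\xi\rangle$ everywhere. By (B.2),
$$
(\mathbf Db)^w\ge D_\rho^w+O(\delta_t+t^{-\beta}).
$$

*Step 3: the potentials.* By (3.3), the contribution of $V_{ij}$ is non-negative. It equals $t^{-1}\widetilde V_{ij}$ when $y_i,y_j\in\operatorname{supp}\rho$. If external potentials are present, then $w_t(y_j)=0$ for $|x_j|\le t^\beta$, so they contribute $O(t^{-\beta(1+\varepsilon)})$. By (3.2) and (3.4),
$$
\frac d{dt}\langle b^w\rangle_t\ge\frac1t\Big\langle D_\rho^w+\sum_{i<j}\rho(y_i)\rho(y_j)\widetilde V_{ij}\Big\rangle_t-C\big(t^{\beta-2}+t^{-\beta(1+\varepsilon)}\big)\|\psi\|_1^2 .
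$$
The error is integrable and $|\langle b^w\rangle_t|\lesssim\|\psi\|_1^2$. Integration in $t$ proves the theorem. ∎

## 4. Proof of the main theorems

We assume (H1)–(H3) throughout, and begin by showing that no mass reaches the speed of light.

**Lemma 4.1.** *If $\psi$ has compact spectral support, there is $c_0<1$ such that $\|1_{|x_j|\ge c_0t}\psi_t\|\to0$ for every $j$.*

*Proof.* Take $k\in C_c^\infty(\mathbb R;[0,1])$ with $k(H)\psi=\psi$. On $\operatorname{Ran}k(H)$ we have $\|p_ju\|\lesssim\|u\|$. Since $|v_j(\xi)|^2$ is a concave increasing function of $|\xi|^2$, Jensen's inequality gives $\|v_j(p_j)u\|\le c_1\|u\|$ there, with $c_1<1$.

Choose $c_1<c_2<c_3<c_0<1$ and $g\in C_c^\infty((c_2,c_3))$, real, with $\int g^2=1$. Let $F(r)=\int_0^rg^2$. For $T\ge1$ put $s=t+T$ and $u=g(|x_j|/s)\psi_t$. By (B.3), $\|u-k(H)u\|\lesssim s^{-1}$. Therefore, by (3.2) and (B.1),
$$
\frac d{dt}\big\langle F(|x_j|/s)\big\rangle_t\le\frac1s\big(\|u\|\,\|v_j(p_j)u\|-c_2\|u\|^2\big)+\frac C{s^2}\le\frac{C'}{s^2}.
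$$
It follows that
$$
\limsup_{t\to\infty}\|1_{|x_j|\ge c_0t}\psi_t\|^2\le\langle\psi,F(|x_j|/T)\psi\rangle+C'/T .
$$
Let $T\to\infty$. ∎

Fix $y^0\in\mathbb B^N$. Let $a=\{j:y_j^0=0\}$, and write $i\sim j$ if $y_i^0=y_j^0$. Let $H'$ be obtained from $H$ by deleting the $U_j$ with $j\notin a$ and the $V_{ij}$ with $i\not\sim j$.

**Proposition 4.2.** *There is $J\in C_c^\infty(\mathbb B^N;[0,1])$, equal to $1$ near $y^0$ and supported in any prescribed neighbourhood of $y^0$, such that*
$$
\operatorname*{s-lim}_{t\to\infty}e^{itH_1}J(x/t)e^{-itH_2}
$$
*exists for $H_1=H_2=H$. If (2.2) holds, the limit exists for all $H_1,H_2\in\{H,H'\}$.*

*Proof. Step 1: the cutoff.* Let $r>0$ be such that $5r$ is smaller than every non-zero number among $|y_j^0|$, $|y_i^0-y_j^0|$ and $1-|y_j^0|$. For $j\notin a$ and $y\in\mathbb B$, set
$$
z_j(y)=y-y_j^0,\qquad F_j(y)=\omega_j(\eta_j(y))-y_j^0\cdot\eta_j(y)+\omega_j^*(y_j^0).
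$$
For $j\in a$, set
$$
z_j(y)=\chi(|y|/r)\,y,\qquad F_j(y)=\int_0^{|y|}\chi(s/r)\,m_js(1-s^2)^{-3/2}ds .
$$
In both cases
$$
\nabla F_j=(\nabla\eta_j)z_j,\qquad F_j\ge0,\qquad F_j(y_j^0)=0,
$$
and $F_j$ has a positive lower bound on $\{|y-y_j^0|\ge2r\}$.

Let $F=\sum_jF_j(y_j)$. Let $\zeta\in C_c^\infty(\mathbb R;[0,1])$ equal $1$ near $0$ and have sufficiently small support. Define
$$
J=\zeta(F),\qquad W_j=\zeta'(F)z_j(y_j),\qquad b=J+\sum_jW_j\cdot q_j .
$$
These functions are supported where $|y_j-y_j^0|\le2r$ for all $j$. Fix $\rho\in C_c^\infty(\mathbb B\setminus\{0\};[0,1])$ equal to $1$ for $r/2\le|y|\le1-3r$.

*Step 2: convergence for $b^w$.* The matrix $\nabla\eta_j$ is symmetric and $\nabla_{y_j}J=(\nabla\eta_j)W_j$. Hence the terms of first order in $\mathbf Db$ cancel, and
$$
\mathbf Db=\sum_{i,j}\big((v_i-y_i)\cdot\nabla_{y_i}W_j\big)\cdot q_j .
$$
A term of this sum vanishes unless $|y_i|,|y_j|\ge r$. Lemma 3.2 therefore gives $|\mathbf Db|\lesssim D_\rho$.

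We turn to the potential terms in (3.2), for large $t$. On the support of $W_j$ we have $|x_j|\ge rt$, so $W_j\cdot\nabla U_j=O(t^{-1-\varepsilon})$. The pair terms with $i\not\sim j$ obey the same bound.

If $i\sim j$, then $z_i$ and $z_j$ are the same function. So $|W_i-W_j|\lesssim|y_i-y_j|$, and $W_i-W_j$ vanishes unless $\max(|y_i|,|y_j|)\ge r$. In that case either $\rho(y_i)\rho(y_j)=1$ or $|x_i-x_j|\ge rt/2$. By (3.3) and (H1),
$$
|(W_i-W_j)\cdot\nabla V_{ij}|\lesssim t^{-1}\rho(y_i)\rho(y_j)\widetilde V_{ij}+t^{-1-\varepsilon}.
$$
Finally, if $H_1\ne H_2$, then (2.2) shows that $H_1-H_2=O(t^{-1-\varepsilon})$ on the support of the differential operator $b^w$.

Let
$$
Q_t'[u]=Q_t[u]+\sum_{i<j,\ i\sim j}\langle u,\rho(y_i)\rho(y_j)\widetilde V_{ij}u\rangle .
$$
With $\phi_t,\psi_t$ as in (3.4), the bounds above and (3.1) give
$$
\Big|\frac d{dt}\langle\phi_t,b^w\psi_t\rangle\Big|\lesssim\frac1tQ_t'[\phi_t]^{1/2}Q_t'[\psi_t]^{1/2}+t^{-1-\varepsilon}\|\phi\|_1\|\psi\|_1 .
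$$
The pairs $i\sim j$ interact in both $H$ and $H'$, so Theorem 3.1 controls $Q_t'$ along both evolutions. By the Cauchy–Schwarz inequality, the integral of the right-hand side over $[T,\infty)$ is $o(1)\|\phi\|_1$ as $T\to\infty$, uniformly in $\phi$. Thus $e^{itH_1}b^w\psi_t$ converges in $H^{-1}$ to some $u_\infty$.

*Step 3: removing the correction.* Put $u(t)=e^{itH_1}J(y)\psi_t$. Lemma 3.2 gives $(W\cdot q)^2\langle\xi\rangle^{-2}\lesssim D_\rho$. By (B.1) and (3.1),
$$
\|(b^w-J)\psi_t\|_{-1}^2\lesssim Q_t[\psi_t].
$$
Moreover, $\|u'(t)\|\lesssim1/t$ by (B.3).

Given $\lambda>0$, Theorem 3.1 provides times $s(t)\in[t,(1+\lambda)t]$ with $Q_{s(t)}[\psi_{s(t)}]\to0$. Comparing $u(t)$ with $u(s(t))$, we obtain
$$
\limsup_{t\to\infty}\|u(t)-u_\infty\|_{-1}\lesssim\lambda .
$$
So $u(t)$ converges in $H^{-1}$. Since it is bounded in $H^1$, it converges in $L^2$. As $H^1$ is dense in $L^2$, the proposition follows. ∎

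The next proposition identifies the states of zero velocity. It requires no information on the thresholds.

**Proposition 4.3.** *Let $\psi\in H^1$ be orthogonal to $\mathcal H_{\rm pp}(H)$. If $\|1_{|x|\ge\delta t}\psi_t\|\to0$ for every $\delta>0$, then $\psi=0$.*

*Proof.* For a bounded function $u(t)$ with values in an $L^2$ space, put
$$
[u]=\limsup_{T\to\infty}\frac1T\int_0^T\|u(t)\|\,dt .
$$
Define $[u]_{-1}$ in the same way with the $H^{-1}$ norm. These seminorms are invariant under shifts of $t$.

*Step 1: distant particles are slow.* We claim that, for large $R$ and every $j$,
$$
\big[\omega_j(p_j)^{1/2}\chi(|x_j|/R)\psi_t\big]\lesssim R^{-\varepsilon/2}. \tag{4.1}
$$
Let $f_0$ be smooth and non-decreasing, with $f_0=0$ on $[0,\frac12]$, $f_0(r)=r$ on $[1,4]$, and $f_0$ constant on $[5,\infty)$. Put $w(x)=f_0(|x|)x/|x|$ and
$$
B_R=\Big(\sum_iw(x_i/R)\cdot\xi_i\Big)^w .
$$
The function $\sigma(r)=\chi(r)^2-\chi(r/2)^2$ takes values in $[0,1]$ and is supported in $[1,4]$. We have $v_i\cdot\nabla w\,\xi_i\ge0$ for every $i$, and $v_j\cdot\xi_j\ge\omega_j$. Hence Lemma 3.3 and (B.2) give
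$$
i[H,B_R]\ge R^{-1}\big(\sigma(|x_j|/R)\,\omega_j(\xi_j)\big)^w+O(R^{-1-\varepsilon}).
$$
Since $\langle B_R\rangle_t$ is bounded uniformly in $R$ and $t$,
$$
\frac1T\int_0^T\big\langle\big(\sigma(|x_j|/R)\,\omega_j\big)^w\big\rangle_t\,dt\le C\Big(\frac RT+R^{-\varepsilon}\Big).
$$
Sum this over the radii $R,2R,\dots,R'/2$, where $\delta T\le R'<2\delta T$. The right-hand sides add up to at most $C(\delta+R^{-\varepsilon})$. The cutoffs add up to $\chi(|x_j|/R)^2-\chi(|x_j|/R')^2$.

The term containing $R'$ tends to zero as $T\to\infty$, because the hypothesis implies $\sup_{0\le t\le T}\|1_{|x|\ge\delta T}\psi_t\|\to0$. Letting $\delta\to0$ and using (B.1), we obtain (4.1).

*Step 2: the induction.* We show, by downward induction on the set $a$, that
$$
[1_{|x^a|\le R}\,\psi_t]=0\quad\text{for all }R>0. \tag{4.2}
$$
For $a=\varnothing$ this says that $\psi=0$.

Assume (4.2) for all sets strictly containing $a$. Put $I=H-h_a$ and $u(t)=1_{|x^a|\le R_1}\psi_t$, where $R_1$ is arbitrary. For $j\notin a$, $i\ne j$ and all $R,\lambda>0$, we have
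$$
[1_{|x_j|\le R}\,u]=0,\qquad[1_{|p_j|\ge\lambda}\,u]=0,\qquad[1_{|x_i-x_j|\le R}\,u]=0 .
$$
The first relation is the induction hypothesis. The second follows from the first and (4.1). The third follows from the second and (B.4), applied in the variable $x_j$.

Every term of $I$ is one of $\omega_j(p_j)$, $U_j$, $V_{ij}$ with $j\notin a$. These operators are bounded from $L^2$ to $H^{-1}$, the potentials vanish at infinity, and $\omega_j(0)=0$. The three relations thus give $[Iu]_{-1}=0$.

For $\varphi\in L^2(X^a)$, let $\Pi_\varphi:L^2(X)\to L^2(X_a)$ be the partial inner product with $\varphi$. If $\varphi\in C_c^\infty$, then $\Pi_\varphi$ is also bounded between the $H^{-1}$ spaces, and $\Pi_\varphi I\psi_t=\Pi_\varphi Iu(t)$ for large $R_1$. Hence $[\Pi_\varphi I\psi_t]_{-1}=0$. This extends to all $\varphi\in L^2$, because $I\psi_t$ is bounded in $L^2$.

With $\varphi_s=e^{ish_a}\varphi$, Duhamel's formula reads
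$$
\Pi_\varphi\psi_{t+s}-\Pi_{\varphi_s}\psi_t=-i\int_0^s\Pi_{\varphi_{s-\tau}}I\psi_{t+\tau}\,d\tau .
$$
By dominated convergence, the right-hand side has vanishing seminorm $[\,\cdot\,]_{-1}$. The left-hand side is bounded in $H^1(X_a)$. Therefore
$$
[\Pi_\varphi\psi_{t+s}-\Pi_{\varphi_s}\psi_t]=0\qquad\text{for every }s\ge0. \tag{4.3}
$$

*Step 3: conclusion.* Suppose that $h_a\varphi=E\varphi$. Multiply the vector in (4.3) by $e^{isE}$ and average over $s\in[0,S]$. This gives
$$
[\Pi_\varphi\psi_t]\le\|\varphi\|\,\Big\|\frac1S\int_0^Se^{-is(H-E)}\psi\,ds\Big\| ,
$$
which tends to zero as $S\to\infty$, since $\psi\perp\ker(H-E)$.

Suppose instead that $\varphi\perp\mathcal H_{\rm pp}(h_a)$. By (4.3), shift invariance and the Cauchy–Schwarz inequality,
$$
[\Pi_\varphi\psi_t]\le\|\psi\|\,\Big\|\frac1S\int_0^S|\varphi_s\rangle\langle\varphi_s|\,ds\Big\|^{1/2}.
$$
By Wiener's theorem, the operator on the right tends to zero in Hilbert–Schmidt norm.

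Thus $[\Pi_\varphi\psi_t]=0$ for every $\varphi$. The operator $1_{|x^a|\le R}\langle p^a\rangle^{-1}$ is compact on $L^2(X^a)$, and $\psi_t$ is bounded in $H^1$. Approximation by operators of finite rank now yields (4.2). ∎

*Proof of Theorem 2.1.* The real functions $g\in C_0(\mathbb B^N)$ for which the limit in (2.1) exists form a closed subalgebra. By Proposition 4.2, this subalgebra separates points and has no common zero. By the Stone–Weierstrass theorem, the limit exists for all $g\in C_0(\mathbb B^N)$.

The limits define a $*$-representation, which is non-degenerate by Lemma 4.1. It is therefore given by a projection-valued measure $E^+$ on $\mathbb B^N$. Lemma 4.1 also extends (2.1) to all bounded continuous $g$. The measure commutes with $e^{isH}$, because $g(x/(t+s))-g(x/t)\to0$ uniformly for $g\in C_c$.

Every eigenvector clearly lies in $\operatorname{Ran}E^+(\{0\})$. The orthogonal complement of $\mathcal H_{\rm pp}(H)$ in this range reduces $H$, so its elements in $H^1$ are dense in it. They vanish by Proposition 4.3. ∎

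We still have to exclude that several particles travel together.

**Lemma 4.4.** *Let $N\ge2$ and suppose that all $U_j$ vanish. Then $E^+(\Delta)=0$, where $\Delta=\{y\in\mathbb B^N:y_1=\dots=y_N\}$.*

*Proof.* It suffices to consider $\psi\in H^1$ with $\psi=E^+(\Gamma)\psi$ for a compact set $\Gamma\subset\Delta$. Let $M=\sum_jm_j$ and
$$
K(\xi)=\sum_j\sqrt{|\xi_j|^2+m_j^2}-\sqrt{\big|\textstyle\sum_j\xi_j\big|^2+M^2}.
$$
The function $K$ is Lipschitz and non-negative. It vanishes exactly when all $\xi_j/m_j$ coincide. Since the total momentum is conserved, $\langle K(p)+\sum V_{ij}\rangle_t$ does not depend on $t$.

Choose $\rho$ so that all $\rho(y_j)$ equal $1$ near $\Gamma$. By Theorem 3.1 there are times $t_n\to\infty$ with $Q_{t_n}[\psi_{t_n}]\to0$. Since $K$ vanishes at $\xi=(\eta_j(y_1))_j$,
$$
K(\xi)\lesssim\sum_j\big(|q_j|+|\eta_j(y_j)-\eta_j(y_1)|\big).
$$
Given $\lambda>0$, Lemma 3.2 then provides a smooth $g\ge0$, vanishing near $\Gamma$ and constant outside a compact set, such that
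$$
K(\xi)\le\lambda+C_\lambda D_\rho+g(y)\langle\xi\rangle\qquad\text{for all }y,\xi .
$$
We have $\|g(y)\psi_t\|\to0$ by Theorem 2.1. So (B.1) and (B.2) give $\limsup_n\langle K(p)\rangle_{t_n}\le\lambda\|\psi\|^2$. Hence $\langle K(p)\rangle_{t_n}\to0$.

Together with the bound in $H^1$, this implies
$$
\|1_{|p_i/m_i-p_j/m_j|\ge\lambda}\,\psi_{t_n}\|\to0\qquad\text{for every }\lambda>0 .
$$
The vector $p_i/m_i-p_j/m_j$ is a multiple of the momentum conjugate to $x_i-x_j$ in centre-of-mass coordinates. By (B.4), $\|1_{|x_i-x_j|\le R}\psi_{t_n}\|\to0$ for every $R$. As $V_{ij}\psi_t$ is bounded in $L^2$ and $V_{ij}$ vanishes at infinity, $\langle V_{ij}\rangle_{t_n}\to0$.

The conserved quantity is therefore zero. Since $V_{ij}\ge0$, we get $\langle\psi,K(p)\psi\rangle=0$. But $K>0$ almost everywhere, so $\psi=0$. ∎

*Proof of Theorem 2.2.* Complex conjugation commutes with all the Hamiltonians, so it is enough to treat $t\to+\infty$.

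*Step 1: existence and orthogonality.* Fix $a$. Let $\xi^0=(\xi_j^0)_{j\notin a}$ be such that the velocities $y_j^0=v_j(\xi_j^0)$ are non-zero and distinct. Put $y_j^0=0$ for $j\in a$. For this point $y^0$ we have $H'=H_a$. Let $J$ be given by Proposition 4.2.

Consider $\phi=\varphi\otimes g$, where $\varphi$ is an eigenfunction of $h_a$ and $\hat g\in C_c^\infty$ is supported close enough to $\xi^0$. Non-stationary phase gives
$$
\|(1-J(x/t))e^{-itH_a}\phi\|\to0 .
$$
By Proposition 4.2, $e^{itH}e^{-itH_a}\phi$ converges. The admissible points $\xi^0$ form an open set of full measure, so such vectors $\phi$ span a dense subspace of $\mathcal H_a$. Hence $\Omega_a^+$ exists.

For these vectors, $x_j/t$ tends to zero if $j\in a$ and stays away from zero if $j\notin a$. Therefore the ranges of different $\Omega_a^+$ are orthogonal.

*Step 2: a criterion.* Let $\mathcal R\subset L^2(X)$ be a closed subspace. Call $y^0\in\mathbb B^N$ *regular* if, for every $\phi$, the limit of $e^{itH}e^{-itH'}\phi$ exists and belongs to $\mathcal R$.

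Let $y^0$ be regular and $\psi\perp\mathcal R$. Put $\phi=\lim e^{itH'}J(x/t)\psi_t$, which exists by Proposition 4.2. Then
$$
\int J\,d\langle\psi,E^+\psi\rangle=\lim_{t\to\infty}\langle\psi_t,J\psi_t\rangle=\lim_{t\to\infty}\langle\psi,e^{itH}e^{-itH'}\phi\rangle=0 .
$$
So the measure $\langle\psi,E^+(\cdot)\psi\rangle$ vanishes in a neighbourhood of every regular point.

*Step 3: no external field.* Suppose that all $U_j$ vanish, and take $\mathcal R=\operatorname{Ran}\Omega_\varnothing^+$. We prove by induction on $N$ that $\mathcal R=L^2(X)$. For $N=1$ we have $H=H_0$.

Let $N\ge2$ and $y^0\notin\Delta$. Then $e^{-itH'}$ is a tensor product of evolutions of smaller systems without external field. By induction, every $e^{-itH'}\phi$ is asymptotic to a solution $e^{-itH_0}\phi_0$. By Step 1, $y^0$ is regular.

Step 2 now shows that any $\psi\perp\mathcal R$ satisfies $\psi=E^+(\Delta)\psi$. By Lemma 4.4, $\psi=0$.

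*Step 4: the general case.* We again use induction on $N$, the case of no particles being trivial. Take $\mathcal R=\bigoplus_a\operatorname{Ran}\Omega_a^+$.

Let $y^0\ne0$ and $a=\{j:y^0_j=0\}$. Then $e^{-itH'}$ is the tensor product of $e^{-ith_a}$, with $|a|<N$, and of evolutions without external field. By induction and Step 3, every $e^{-itH'}\phi$ is asymptotic to a sum
$$
\sum_{a'\subset a}e^{-itH_{a'}}\phi_{a'},\qquad\phi_{a'}\in\mathcal H_{a'} .
$$
(This is clear for product vectors, and it extends by linearity and density.) By Step 1, $y^0$ is regular.

Hence any $\psi\perp\mathcal R$ satisfies $\psi=E^+(\{0\})\psi$. By Theorem 2.1,
$$
\psi\in\mathcal H_{\rm pp}(H)=\operatorname{Ran}\Omega^+_{\{1,\dots,N\}}\subset\mathcal R ,
$$
and so $\psi=0$. ∎

## Appendix A. The molecular Hamiltonian

The potentials (2.3) plainly satisfy (H1) and (H2). We verify (H3) for $H$; the same argument applies after deleting particles or potentials.

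Up to bounded operators, we may take $\kappa=0$ and replace $H_0$ by $T=\sum_j|p_j|$. Let $V=\sum_{i<j}V_{ij}$ and $u\in C_c^\infty$. We use the pointwise inequality [CC]
$$
2\operatorname{Re}(\bar u\,|p|u)\ge|p|(|u|^2).
$$
In $\mathbb R^3$, the function $|p||x|^{-1}$ is a positive multiple of $|x|^{-2}$. Hence $\operatorname{Re}\langle|p_k|u,V_{ij}u\rangle\ge0$ for $k\in\{i,j\}$. For the other $k$, the two operators are non-negative and commute, so the same inequality holds.

Together with Hardy's inequality, this gives
$$
\|Vu\|\lesssim\|Tu\|\le\|(T+sV)u\|\qquad\text{for all }s\ge0 .
$$
Finitely many applications of the Kato–Rellich theorem show that $T+V$ is self-adjoint on $H^1$.

Next, Hardy's inequality $|x|^{-2}\le4p^2$ and a partition of unity give $U_j^2\le(\nu|p_j|+C)^2$ for some $\nu<1$. Since the square root is operator monotone, $|U_j|\le\nu|p_j|+C$. Therefore
$$
\Big\|\sum_jU_ju\Big\|^2\le\sum_{i,j}\langle u,|U_i||U_j|u\rangle\le\|(\nu T+NC)u\|^2 .
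$$
Thus $\sum_jU_j$ has relative bound at most $\nu$ with respect to $T+V$, and (H3) follows.

## Appendix B. Weyl calculus

For $L\ge1$, a family of smooth functions $b(x,\xi)$ belongs to $S_L^k$ if
$$
|\partial_x^\alpha\partial_\xi^\gamma b|\le C_{\alpha\gamma}L^{-|\alpha|}\langle\xi\rangle^k
$$
with constants independent of the parameters. We write $b^w$ for the Weyl quantization of $b$. In particular, $(W(x)\cdot\xi)^w=\frac12(W\cdot p+p\cdot W)$.

After the substitution $x=Lx'$, this is the semiclassical calculus with $h=1/L$ of [Zw, Chapter 4]. Operators with symbols in $S_L^k$ are uniformly bounded from $H^s$ to $H^{s-k}$. If $b_1\in S_L^k$ and $b_2\in S_L^l$, then
$$
b_1^wb_2^w=(b_1b_2)^w+L^{-1}r_1^w,\qquad i[b_1^w,b_2^w]=\{b_1,b_2\}^w+L^{-2}r_2^w,\qquad r_1,r_2\in S_L^{k+l}. \tag{B.1}
$$
The sharp Gårding inequality [Zw, Theorem 4.32], conjugated by $\langle p\rangle^{-1/2}$, gives
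$$
0\le b\in S_L^1\quad\Longrightarrow\quad\langle u,b^wu\rangle\ge-CL^{-1}\|u\|_1^2. \tag{B.2}
$$

We also use two elementary bounds. First, let $g\in C_c^\infty$ depend on some or all of the $x_j$, and let $k\in C_c^\infty(\mathbb R)$. Since $\omega_j$ is Lipschitz, Fourier inversion gives
$$
\|[H,g(x/L)]\|+\|[k(H),g(x/L)]\|\lesssim L^{-1}. \tag{B.3}
$$
Second, a computation of the Hilbert–Schmidt norm on $L^2(\mathbb R^d)$ gives
$$
\|1_{|x-x_0|\le R}\,1_{|p|\le\lambda}\|\lesssim(R\lambda)^{d/2}, \tag{B.4}
$$
uniformly in $x_0$.
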